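\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathscr N}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}\ }

\title{Holonomic $\mathscr D$-modules and the algebraic reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every irreducible meromorphic flat connection on a compact
K\"ahler manifold comes from a projective variety, up to a generically finite
cover and twists of rank one. Nothing is assumed about the monodromy, and the
singularities may be irregular. This reduces simple holonomic
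$\mathscr D$-modules and complex Hodge modules on such manifolds to algebraic
ones and those of rank one, and answers a question of Villadsen. The proof uses
harmonic maps to buildings, where the Stokes data enter after reduction to a
finite field.
\end{abstract}
\maketitle

\section{Introduction}

The theory of Hodge modules on projective varieties is built by induction along
pencils, whereas a compact K\"ahler manifold may have no non-constant
meromorphic function at all. Villadsen \cite{Vi} observed that a Hodge module
with an integral structure supplies its own pencil, as soon as its period map is
non-constant. He raised the problem of constructing meromorphic functions from
more general coefficients \cite[\S1.1]{Vi}. The difficulty is that the
monodromy need not be discrete, so that there is no period image to compactify.

We solve this problem for all holonomic $\mathscr D$-modules. There are in fact
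enough meromorphic functions to account for the entire semisimple part of the
differential Galois group.

\begin{theorem}\label{main}
Let $E$ be a meromorphic flat connection on a compact connected K\"ahler
manifold $X$, and suppose that the identity component of $\Gal(E)$ is
semisimple. Then there are a cover $\pi\colon X'\to X$, a surjective holomorphic
map $g\colon X'\to Y$ to a projective manifold, and a meromorphic flat
connection $W$ on $Y$ such that $\pi^*E\cong g^*W$.
\end{theorem}

A \emph{cover} is a generically finite surjection from a compact connected
K\"ahler manifold, and $\Gal(E)$ is the differential Galois group (see
Section~\ref{conn}). A local system on a dense Zariski open subset of $X$
defines a regular connection, whose Galois group is the Zariski closure of the
monodromy.

\begin{corollary}\label{structure}
Let $E$ be an irreducible meromorphic flat connection on $X$. Then there are
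$\pi$ and $g$ as above with
\[
\pi^*E\cong\bigoplus_j L_j\otimes g^*W_j,
\]
where the $L_j$ have rank one. If $E$ is regular, the $L_j$ and $W_j$ can be
taken regular. If $E$ is the regular connection of a polarizable complex
variation of Hodge structure (VHS), the $L_j$ can be taken unitary and the $W_j$
to underlie polarizable complex VHS.
\end{corollary}

Thus every simple holonomic $\mathscr D$-module on a compact K\"ahler manifold
is the minimal extension of a summand of some $\pi_*(L\otimes g^*W)$, where $\pi$
covers its support, $L$ has rank one and $W$ is algebraic. The same holds for
simple complex perverse sheaves and simple polarizable complex Hodge modules.

\begin{corollary}\label{algdim}
Let $a(X)$ denote the algebraic dimension of $X$.
\begin{enumerate}
\item The period map of a polarizable complex VHS on a dense Zariski open subset
of $X$ has rank at most $a(X)$.
\item If $a(X)=0$, then $\Gal(E)$ is virtually solvable for every $E$. In
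particular, every complex linear representation of the fundamental group of a
dense Zariski open subset has virtually solvable image.
\end{enumerate}
\end{corollary}

Tori of algebraic dimension zero and their Kummer quotients show that the twists
and the cover in Corollary~\ref{structure} are needed. The K\"ahler assumption
is needed as well: a compact quotient $\Gamma\backslash\mathrm{SL}_2(\C)$ has
algebraic dimension zero and carries a local system with Zariski dense monodromy
in $\mathrm{SL}_2$.

\subsection{Outline of the proof}

The essential case is that of a manifold none of whose covers has a non-zero
holomorphic $1$-form (Section~\ref{noforms}). On such a manifold, a
pluriharmonic map of moderate growth to a building must be constant, since its
differential is a multivalued $1$-form. We construct such maps twice. The first
construction starts from a local system with arbitrary local monodromy, and
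leads to the conclusion that all monodromy groups are finite. The second starts
from the Stokes filtrations of an irregular connection with trivial monodromy,
reduced to a finite field.

Both maps have infinite energy, and there may be no curves or surfaces to which
one could restrict them. We use instead a pointwise identity. If a weighted flag
prescribes the expected singular part of $du$, then subtracting that part changes
the energy form of $u$ only by explicit terms, most of which are $dd^c$-closed.
The Bochner argument then runs as for maps of finite energy.

In Section~\ref{general} we deduce Theorem~\ref{main}, by studying a fibration
with the smallest possible fibres inside those of the algebraic reduction.

\subsection{Related work}

For connections without poles, Theorem~\ref{main} is due to Zuo \cite{Zu} and
Campana--Claudon--Eyssidieux \cite{CCE}. A proof of Campana's abelianity
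conjecture for compact manifolds has been given in \cite{OAI}. The case of an
integral VHS, which we use, is \cite[Corollary 2.22]{Vi}. Quasi-projective
varieties are studied in \cite{CDY}. There the question of algebraicity does not
arise. I know of no earlier version of Theorem~\ref{main} allowing arbitrary
local monodromy or irregular singularities.

The passage from harmonic maps to integrality and rigidity follows
Gromov--Schoen \cite{GS}, Simpson \cite{Si} and Katzarkov \cite{Kr}. On open
manifolds such maps were constructed by Corlette \cite{Co} and Jost--Zuo
\cite{JZ}. For arbitrary local monodromy on quasi-projective varieties they are
due to Mochizuki \cite{Mo07} and Brotbek--Daskalopoulos--Deng--Mese \cite{BDDM}.
The idea that exponential asymptotics of flat sections define a harmonic map to
a building appears, for WKB problems on curves, in \cite{KNPS}. The decomposition
theorem for complex Hodge modules along K\"ahler morphisms is Mochizuki's
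\cite{Mo22}, and is not used here.

\section{Preliminaries}

\subsection{Connections}\label{conn}

A \emph{connection} on $X$ will mean a torsion-free coherent sheaf $E_0$ with a
flat connection $E_0\to E_0(*D)\otimes\Omega^1_X$, for some divisor $D$.
Morphisms are flat meromorphic maps, so $D$ may be enlarged and the lattice
$E_0$ may be changed. Every coherent $\mathcal O_X(*D)$-module with flat
connection has such a lattice \cite{Ma}.

Connections form a Tannakian category, which is a bimeromorphic invariant. We
write $\Gal(E)$ for the group of the subcategory generated by $E$. If $\pi$ is a
cover, $\Gal(\pi^*E)$ has finite index in $\Gal(E)$, and it is connected for a
suitable $\pi$. This is proved with the functor $\pi_*$ as in the algebraic case
\cite{Ka}. Every finite \'etale cover of a Zariski open subset of $X$ is induced
by a cover of $X$ \cite[Lemma 2.21]{Vi}.

\begin{lemma}\label{torus}
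Let $X\to A$ be a generically finite surjection onto a compact torus. If neither
the ramification divisor nor the polar divisor of $E$ has a component mapping
onto a divisor, then $\Gal(E)$ is abelian.
\end{lemma}

\begin{proof}
By purity of the branch locus, the Stein factorization $A'$ is \'etale over $A$,
hence a torus. On $A'$, the reflexive hull of a lattice carries a connection
that is holomorphic outside codimension two, hence everywhere. So $E$ comes from
a representation of $\pi_1(A')$.
\end{proof}

\subsection{Fibrations}

A \emph{fibration} is a surjection $g\colon X\to Z$ with connected fibres between
compact K\"ahler manifolds. We write $F$ for a very general fibre and
$q(F)=h^0(F,\Omega_F^1)$. We use the following results of Fujiki and Campana.
\begin{enumerate}
\item[(F1)] The spaces of cycles of a compact K\"ahler manifold, absolute or
relative to $g$, have countably many irreducible components, each of which is
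compact and bimeromorphic to a K\"ahler manifold \cite{Fu78}.
\item[(F2)] There are meromorphic maps over $Z$ from $X$ to compact spaces
bimeromorphic to K\"ahler manifolds which induce on $F$ the algebraic reduction
and the Albanese map, respectively \cite{Ca81,Ca85,Fu83}.
\item[(F3)] If $F$ is projective and $q(F)=0$, then $g$ is \emph{Moishezon},
that is, $X$ is bimeromorphic over $Z$ to a subvariety of $\PP(\mathscr E)$ for
a coherent sheaf $\mathscr E$ on $Z$ \cite{Ca81,Fu83}.
\end{enumerate}

\subsection{Norms and weighted flags}

Let $K$ be $\C$, a finite extension of $\mathbb Q_p$, or a finite field with the
trivial absolute value. Let $V$ be a $K$-vector space of dimension $r$ with a
norm on $\det V$. Let $\N$ be the space of Hermitian, respectively ultrametric,
norms on $V$ that induce it. The norms for which a basis $e_1,\dots,e_r$ is
orthogonal form an \emph{apartment}, with Euclidean coordinates $\log\|e_k\|$.
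This makes $\N$ a proper CAT(0) space. It is a symmetric space, a Bruhat--Tits
building, or the cone over a finite spherical building. We refer to the last two
cases as \emph{buildings}, and use the theory of harmonic maps to them from
\cite{GS}.

Fix a basis. For $S\subset\{1,\dots,r\}$, let $V_S$ be the span of the $e_k$ with
$k\in S$, and define a Lipschitz function on $\N$ by
\[
b_S=\log\Big\|\bigwedge_{k\in S}e_k\Big\|.
\]
Let $v_S$ be its gradient. On a building $b_S$ is affine on each chamber. We
choose for each cell a chamber containing it, and take all gradients there. Any
point or chamber lies in an apartment whose basis is adapted to a given flag.
Hence
\begin{equation}\label{gram}
\langle v_S,v_T\rangle=|S|-|S||T|/r\qquad\text{for }S\subset T.
\end{equation}

Now let $V$ be a local system on a complex manifold, with a flat norm on
$\det V$. A \emph{weighted flag} is a real filtration of each fibre $V_x$ which
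is locally of the form
\[
V_x^{\le s}=\langle e_k : a_k(x)\le s\rangle,
\]
for a flat basis $e_k$ and smooth real functions $a_k$ with sum zero. For proper
non-empty $S$, put
\[
m_S=\max\Big(0,\ \min_{k\notin S}a_k-\max_{k\in S}a_k\Big).
\]
At each point the sets $S$ with $m_S>0$ are nested, and the corresponding $V_S$
are the steps of the filtration. Moreover, $-\sum_S m_S(1_S-|S|/r)=(a_k)_k$.

A \emph{section} $u$ is a field of norms on $V$ which is locally a $W^{1,2}$ map
to $\N$. We write $b_S$ for $b_S\circ u$, and define almost everywhere
\[
M=M(u)=-\sum_S dm_S\otimes v_S(u).
\]
Let $d^c=i(\bar\partial-\partial)=Jd$. For a $1$-form $\xi$ with values in a
Euclidean space, $\Phi(\xi)=\langle\xi\wedge J\xi\rangle$ is a semipositive
$(1,1)$-form. Its trace is a constant multiple of $|\xi|^2$. Almost everywhere
$dm_S$ vanishes where $m_S$ does, so \eqref{gram} gives
\[
\Phi(M)=\Phi(JM)=\Phi_0:=\sum_k da_k\wedge d^ca_k,
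\]
independently of $u$. Since $\langle du,v_S\rangle=db_S$ almost everywhere,
expanding yields
\begin{align}
\Phi(du-JM)&=\Phi(du)+\Phi_0+2\sum_S(dm_S\wedge db_S)^{1,1},\label{tameid}\\
\Phi(du-M)&=\Phi(du)+\Phi_0+2\sum_S(db_S\wedge d^cm_S)^{1,1}.\label{wildid}
\end{align}
All terms depend only on $u$ and the weighted flag.

\subsection{A criterion for pluriharmonicity}

Let $(X,\omega_X)$ be compact K\"ahler of dimension $n$, let $D=\sum D_i$ be a
simple normal crossings divisor, and let $U=X\setminus D$. Choose defining
sections $s_i$ with $|s_i|<e^{-1}$, and put
\[
\psi=\sum_i\log(-\log|s_i|^2),\qquad \omega=A\omega_X-dd^c\psi\quad(A\gg0).
\]
This is a complete K\"ahler metric of Poincar\'e type and finite volume. Norms,
masses and harmonicity refer to $\omega$ from now on. The function $\psi$ is
square integrable, $d\psi$ and $dd^c\psi$ are bounded, and
$\Delta\psi:=\operatorname{tr}_\omega dd^c\psi\le-1/2$ outside a compact set.

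\begin{lemma}\label{bochner}
Let $u$ be a harmonic section on $U$. Suppose that $\Phi(du)=P+Q+R$, where $P$
is a current with measure coefficients and finite mass, $dd^cQ=0$, and
$dd^cR=d\xi$ for a smooth form $\xi$ with $\xi$ and $d\xi$ bounded. Then $u$ is
pluriharmonic.
\end{lemma}

\begin{proof}
We may assume $n\ge2$. For every test function $\chi\ge0$, the Siu--Sampson
formula gives
\begin{equation}\label{siu}
\int\chi\,\beta\,\omega^n=\int dd^c\chi\wedge\Phi(du)\wedge\omega^{n-2},
\end{equation}
where $\beta\ge0$ vanishes identically only if $u$ is pluriharmonic. For $K=\C$
see \cite{Sam,Si}; in that case $\beta=0$ says that $u$ defines a harmonic
bundle.

For buildings, \eqref{siu} follows as in \cite[Theorem 7.2]{GS}. The map $u$ is
locally Lipschitz. Outside a closed set of Hausdorff codimension two it locally
takes values in an apartment. There
$dd^c\Phi(du)=-\langle dd^cu\wedge dd^cu\rangle$, and $\beta$ is a positive
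multiple of $|dd^cu|^2$. The cutoffs of \cite[Theorem 6.4]{GS} justify a first
integration by parts and show that $dd^cu\in L^2_{\rm loc}$. The second is
allowed because $\Phi(du)$ is locally bounded and the singular set has zero
$(2n-1)$-dimensional measure.

Take $\chi_j=\chi(\psi/j)$ for a fixed cutoff $\chi$ equal to $1$ near $0$. Then
$d\chi_j$ and $dd^c\chi_j$ tend to zero uniformly. On the right of \eqref{siu},
$Q$ contributes nothing and the contribution of $P$ tends to zero. That of $R$ is
$-\int d\chi_j\wedge\xi\wedge\omega^{n-2}$, which also tends to zero.
\end{proof}

\section{Manifolds without one-forms}\label{noforms}

Throughout this section, $X$ is a compact connected K\"ahler manifold with
\begin{equation}\tag{$*$}
q(X')=0\quad\text{for every cover }X'\text{ of }X.
\end{equation}

\begin{theorem}\label{key}
Under $(*)$, $\Gal(E)$ is virtually solvable for every connection $E$ on $X$.
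\end{theorem}

Condition $(*)$ passes to covers. It implies $a(X)=0$, since a non-constant
meromorphic function would give a cover mapping onto an elliptic curve. The
classes of the prime divisors of $X$ are then linearly independent: as
$\operatorname{Pic}^0(X)=0$, a relation would give a non-constant meromorphic
function. Hence $H^1(U,\C)=0$ for every dense Zariski open $U$. A closed
meromorphic $1$-form on a cover is therefore the differential of a meromorphic
function, and so vanishes.

\begin{lemma}\label{spectral}
Let $u$ be a pluriharmonic section on $U=X\setminus D$ such that
$|du|\prod|s_i|^N\in L^2$ for some $N$. If $\N$ is a building, then $u$ is flat,
that is, locally constant. If $K=\C$, then the Higgs field of $u$ is nilpotent.
\end{lemma}

\begin{proof}
On a dense open set we locally have closed holomorphic $1$-forms
$\eta_1,\dots,\eta_r$, well defined up to order. For a building they are the
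forms $\partial u_k$, where the $u_k$ are the coordinates of $u$ in an
apartment. For $K=\C$ they are the eigenvalues of the Higgs field $\theta$. These
are closed, because $\theta$ is closed for the Chern connection and commutes
with its spectral projectors.

The elementary symmetric functions of the $\eta_k$ are holomorphic symmetric
differentials on $U$. (For buildings they are locally bounded, so they extend
over the singular set.) By the growth assumption and the mean value inequality,
they are meromorphic on $X$. So the $\eta_k$ are the branches of an analytic
subvariety of a projective bundle over $X$. On a resolution of each component
they define a closed meromorphic $1$-form, which must vanish.
\end{proof}

\subsection{Monodromy}

Let $K$ be $\C$ or a finite extension of $\mathbb Q_p$, and let $V$ be an
absolutely irreducible $K$-local system on $U$. Since $H^1(U,\mathbb R)=0$, there
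is a flat norm on $\det V$.

Choose neighbourhoods $N_i$ of $D_i$ on which the local monodromies $T_i$ are
commuting automorphisms of $V$. On $N_i\cap U$ we have $V=\bigoplus_cV_{i,c}$,
where the eigenvalues of $T_i$ on $V_{i,c}$ have absolute value $e^c$. Let $F_i$
be a smooth function on $X\setminus D_i$ which equals $(2\pi)^{-1}\log|s_i|$
near $D_i$ and vanishes outside a compact subset of $N_i$. Then
$dd^cF_i=-\Theta_i$ off $D_i$, where $\Theta_i$ is a smooth closed form,
compactly supported in $N_i$, representing the class of $D_i$.

Locally choose a flat basis adapted to all these decompositions, say
$e_k\in V_{i,\mu_i(k)}$. The functions
\[
a_k=\sum_i\mu_i(k)F_i
\]
define a weighted flag on all of $U$.

\begin{proposition}\label{tame}
There is a pluriharmonic section $u$ with $w(u):=du-JM(u)\in L^2$.
\end{proposition}

\begin{proof}
\step{Step 1: Some section has $w\in L^2$.}
Cover $X$ by finitely many small coordinate polydiscs $B$, such that
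$\overline B\subset N_i$ whenever $B$ meets the support of $F_i$. These indices
$i$ give a joint decomposition $V=\bigoplus V_\mu$ on $B\cap U$. Call a norm
\emph{split} if this decomposition is orthogonal. The split norms form a convex
subset of $\N$, on which rescaling the summands is a translation along a
Euclidean factor. Along a split section, $JM$ is the infinitesimal rescaling of
$V_\mu$ by $\sum_i\mu_id^cF_i$.

Write $D\cap B=\{z_1\cdots z_l=0\}$, $\vartheta_i=\arg(z_i)/2\pi$ and
$\varrho=1-\sum_{i\le l}\log|z_i|$. Then $\sum_i\mu_id^cF_i$ differs from
$\sum_{i\le l}\mu_id\vartheta_i$ by a bounded form. We construct a split section
on $B\cap U$ with $w$ bounded.

If $K$ is $p$-adic, triangularize the $T_i$ over an extension and take a norm
whose values on the basis increase rapidly. This gives a norm on $V_\mu$ that
each $T_i$ multiplies by $e^{\mu_i}$. Its product with
$\exp\sum\mu_i\vartheta_i$ is single-valued and has the required property.

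If $K=\C$, work on each joint generalized eigenspace, with a flat basis $e_k$ in
which the $T_i$ are upper triangular. Declare the single-valued frame
$\exp(-\sum\vartheta_i\log T_i)e_k$ orthogonal, with norms $\varrho^k$. The
nilpotent parts of the $\log T_i$ then have norm $O(1/\varrho)$, whereas
$|d\vartheta_i|=O(\varrho)$ and $d\log\varrho$ is bounded. So $w$ is bounded. In
both cases we finally rescale to normalize the determinant.

On overlaps, two of these sections are at distance $O(1+\psi)$. We glue them one
at a time by geodesic interpolation with cutoff functions $\phi$. By convexity,
the interpolation of split sections $u,u'$ is split and satisfies
\[
|w|\le C\big(|w(u)|+|w(u')|+|d\phi|\operatorname{dist}(u,u')\big).
\]
The glued section thus has $w\in L^2$.

\step{Step 2: Minimization.}
Take a minimizing sequence for $\int|w|^2$. Its energy is bounded on compact
sets. View the sections as equivariant maps on the universal cover, and choose a
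relatively compact domain containing a ball and its translates by a finite set of
generators. By the Poincar\'e inequality, each map is at bounded $L^2$ distance
there from a point of $\N$ which the generators move a bounded distance. These
points stay bounded. Otherwise the monodromy would fix a point at infinity, and
hence a flag.

A subsequence therefore converges in $L^2_{\rm loc}$ to a section $u$. The last
term of \eqref{tameid} is linear in the $db_S$ with locally bounded
coefficients. So the functional is lower semicontinuous on each relatively
compact open set, and hence on $U$. Thus $u$ minimizes it. A variation supported
in a small ball changes $\sum dm_S\wedge db_S$ by the differential of a compactly
supported form. By \eqref{tameid}, it changes our functional and the energy by
the same amount. Hence $u$ is harmonic.

\step{Step 3: Pluriharmonicity.}
The form $\sum dm_S\wedge db_S$ is closed, so its $(1,1)$-part is $dd^c$-closed.
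By \eqref{tameid} and Lemma~\ref{bochner}, it suffices to show that
\[
dd^c\Phi_0=-\sum_{i,j}c_{ij}\Theta_i\wedge\Theta_j,
\qquad c_{ij}=\sum_k\mu_i(k)\mu_j(k),
\]
is exact on $X$. Here $c_{ij}$ is locally constant on $N_i\cap N_j$. Choose
smooth norms on the $\det V_{i,c}$, with local flat generators $\sigma_c$. Then
$\sum_cc\,d\log\|\sigma_c\|$ is a closed $1$-form on $N_i\cap U$ with period
$c_{ij}$ around $D_j$. By the Gysin sequence, $\sum_jc_{ij}\Theta_j$ is exact on
$N_i$. Its product with the closed, compactly supported form $\Theta_i$ is
therefore exact on $X$.
\end{proof}

\begin{proposition}\label{finite}
Every complex local system on $U$ has finite monodromy.
\end{proposition}

\begin{proof}
We have $|M|\le C\sum|\log|s_i||$, so Lemma~\ref{spectral} applies to the
sections just constructed. Hence every absolutely irreducible $p$-adic
representation of $\pi_1(U)$ preserves a norm. It follows that all
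representations over $\overline{\mathbb Q}$ have integral traces. A non-constant
function on an irreducible variety over $\overline{\mathbb Q}$ omits only
finitely many values, so the traces are constant on each component of the
representation variety. There are thus only finitely many characters in each
rank. Each irreducible representation $V$ is defined over a number field, and
preserves a lattice over its ring of integers.

Now take $K=\C$. The Higgs field $\theta$ of $u$ is nilpotent, so the symmetric
tensor $\langle\partial u,\partial u\rangle$ vanishes. Near a general point of
$D_i$, the corresponding tensor for $JM$ has leading term
$-c_{ii}(\partial F_i)^2$. If $c_{ii}\ne0$, this forces $|w|\ge c|dF_i|$ there,
which is not square integrable. Hence all $\mu_i(k)$ vanish, and $u$ has finite
energy.

We apply Simpson's argument \cite[\S4]{Si}. Let $\nabla$ be the unitary part of
the flat connection. For $|\lambda|=1$, the connection
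$\nabla+\lambda\theta+\bar\lambda\theta^*$ is flat, and $u$ is a harmonic metric
of finite energy for it. Its character is continuous in $\lambda$, hence
constant, so it is isomorphic to $V$.

Harmonic metrics of finite energy on $V$ are unique up to a scalar. Indeed, if
$\delta$ is the distance between two of them, then $\delta$ and
$\sqrt{1+\delta^2}$ are subharmonic with square integrable gradient. Integrating
against the $\chi_j$ shows that both are harmonic, so $\delta$ is constant. The
two metrics then differ by a flat endomorphism, which is a scalar.

So there is a $\nabla$-parallel unitary automorphism conjugating $\theta$ to
$\lambda\theta$. For $\lambda$ of infinite order, its eigenspaces make $V$ a
polarized complex VHS. The same holds for all Galois conjugates of $V$. Their sum
is a polarizable VHS with an integral structure, and its local monodromies are
quasi-unipotent by Kronecker's theorem. By \cite[Corollary 2.22]{Vi}, the rank of
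the period map of such a VHS is at most $a(X)=0$. The monodromy is therefore
unitary and discrete, hence finite.

An arbitrary local system now becomes unipotent on a finite \'etale cover $U'$ of
$U$. Since $H^1(U',\C)=0$, it is trivial there.
\end{proof}

\subsection{Stokes data}

By Proposition~\ref{finite}, we may pass to a cover on which the local system of
$E$ is trivial. To prove Theorem~\ref{key}, it suffices to show that all
irreducible subquotients then have rank one. So let $E$ be irreducible, with
constant local system $V=\C^r$.

By Kedlaya's resolution of turning points, which holds for complex analytic
spaces \cite{Ke}, we may assume after blowing up that $E$ has a good formal
structure along a simple normal crossings divisor $D$. We need the following
consequences; see \cite[Chapters 2--3]{Mo11} and \cite[Chapter 12]{Sab}.

Near a point of $D=\{z_1\cdots z_l=0\}$ there are \emph{irregular values}
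$\mathfrak a_1,\dots,\mathfrak a_r$. These are meromorphic in
$z_1^{1/e},\dots,z_l^{1/e},z_{l+1},\dots,z_n$ with poles on $D$. They are well
defined up to order and up to holomorphic functions of these variables. Each
difference $\mathfrak a_k-\mathfrak a_{k'}$ is holomorphic, or a unit times a
monomial with non-positive exponents. Finally, let $\widetilde X$ be the real
oriented blowup along the components of $D$. Each point of
$\partial\widetilde X$ has a neighbourhood, called a \emph{sector}, and a basis
$e_k$ of $V$ with the following property: the matrix of the frame
$e^{-\mathfrak a_k}e_k$ in a meromorphic frame of $E$ has moderate growth, and so
does its inverse.

Cover $\partial\widetilde X$ by finitely many sectors, each relatively compact in
a larger one.

\begin{lemma}\label{weights}
There are smooth complex functions $\tilde{\mathfrak a}_k$ on the sectors, zero
outside a small neighbourhood of $D$, with the following properties.
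\begin{enumerate}
\item The function $\tilde{\mathfrak a}_k-\mathfrak a_k$ and its images under $d$
and $dd^c$ are bounded.
\item The unordered collection of germs $\tilde{\mathfrak a}_k$ at a point of $U$
does not depend on the sector.
\item The bases $e_k$ and the functions
$a_k=\operatorname{Re}(\tilde{\mathfrak a}_k-\frac1r\sum_j\tilde{\mathfrak a}_j)$
define a weighted flag on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $D$ by finitely many polydiscs $B_\alpha$, relatively compact in larger
ones on which irregular values $\mathfrak a_k^\alpha$ are given. Let
$\phi_\alpha$ be a subordinate partition of unity near $D$. Let $\chi_j$ be a
cutoff equal to $1$ near $D_j$ and supported in $\{|s_j|\le\epsilon\}$, with
$\epsilon$ small. Put $I(x)=\{j:|s_j(x)|\le\epsilon\}$.

For a Laurent series $\mathfrak a$ on $B_\alpha$, let $\mathfrak a_I$ be the sum
of the monomials whose exponent in $z_j$ is negative exactly for $j\in I$. Put
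\[
T_\alpha\mathfrak a=\sum_I\Big(1-\prod_{j\in I}(1-\chi_j)\Big)\mathfrak a_I .
\]
Then $T_\alpha\mathfrak a-\mathfrak a$ is smooth in the ramified coordinates. The
germ of $T_\alpha\mathfrak a$ at $x$ vanishes if $\mathfrak a$ has no pole along
any $D_j$ with $j\in I(x)$.

If $I(x)\neq\emptyset$, then $x$ is within $O(\epsilon)$ of a point of
$\partial\widetilde X$ over $\bigcap_{j\in I(x)}D_j$. Match the irregular values
of the various $B_\alpha\ni x$ at that point, and set
$\tilde{\mathfrak a}_k=\sum_\alpha\phi_\alpha T_\alpha\mathfrak a_k^\alpha$ near
$x$. The ambiguity in the matching does not affect the germs
$T_\alpha\mathfrak a_k^\alpha$. This proves (1) and (2).

For (3), let $x$ lie in two sectors, and suppose $e_k$ has a non-zero coefficient
on the vector $e'_{k'}$ of the second basis. We must show
$a'_{k'}(x)\le a_k(x)$. Put $\mathfrak b=\mathfrak a'_{k'}-\mathfrak a_k$, so
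that $e^{\mathfrak b}$ has moderate growth on the intersection of the larger
sectors. Let $I$ be the set of $j\in I(x)$ such that $\mathfrak b$ has a pole
along $D_j$. If $I$ is empty, the two weights agree.

Otherwise $\mathfrak b$ is a unit times a monomial, whose argument is an open map
on the boundary. Moderate growth therefore confines this argument to the open
left half-plane. By compactness,
$\operatorname{Re}\mathfrak b(x)\le-c|\mathfrak b(x)|$ with $c>0$ independent of
small $\epsilon$. In each chart, the terms $\mathfrak b_{I'}$ with $I'\supset I$
have coefficient $\lambda=1-\prod_{j\in I}(1-\chi_j)$ in $T_\alpha\mathfrak b$.
The other terms have coefficient at most $\lambda$ and size
$O(\epsilon^{1/e})|\mathfrak b|$. Hence
\[
\tilde{\mathfrak a}'_{k'}-\tilde{\mathfrak a}_k
=\lambda\,\mathfrak b\,\big(1+O(\epsilon^{1/e})\big)
\]
at $x$, and the real part is non-positive.
\end{proof}

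For a subspace $L\subset V$, let $B_L(x)$ be the sum of the weights of the
filtration induced on $L$. On a sector,
\begin{equation}\label{BL}
B_L=-\sum_S\Big(\dim(L\cap V_S)-\frac{|S|\dim L}{r}\Big)m_S .
\end{equation}
It is also the maximum of the sums $\sum_{k\in S}a_k$, taken over the non-zero
Pl\"ucker coordinates $S$ of $L$. Hence $dd^cB_L\ge-C\omega$.

\begin{lemma}\label{infinite}
If $0\ne L\ne V$, then $dd^cB_L$ has infinite mass on $U$.
\end{lemma}

\begin{proof}
Suppose the mass is finite. Near a smooth point of $D=\{z=0\}$, Fubini's theorem
shows that $dd^cB_L$ has finite mass on almost every transversal punctured disc.
So the means of $B_L$ over the circles $|z|=t$ are $O(|\log t|)$.

Let $\sigma$ be a generator of $\det L$, written in a meromorphic frame of
$\bigwedge^{\dim L}E$. By the defining property of the sectors,
\[
\log|\sigma|=B_L+\frac{\dim L}{r}\operatorname{Re}\sum_k\mathfrak a_k
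+O(|\log|z||).
\]
The polar part of $\sum\mathfrak a_k$ is single-valued, so the circle means of
$\log|\sigma|$ are also $O(|\log t|)$. The curve $[\sigma]$ in projective space
thus has finite area and extends over $z=0$. By Levi's extension theorems, $L$
defines a meromorphic subbundle of $E$ along the smooth part of $D$, and then on
all of $X$. This contradicts irreducibility.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
\step{Step 1: Reduction to a finite field.}
The finitely many transition matrices between the bases, and their inverses, are
defined over a finitely generated subring of $\C$. Reduce them at a general
closed point, with finite residue field $K$. Vanishing entries remain zero, so we
get a weighted flag on $K^r$ with the same $a_k$. By Chevalley's constructibility
theorem, we may assume that for every subspace $L\subset K^r$, some subspace of
$\C^r$ has the same dimension and the same intersection dimensions with all the
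$V_S$ of all sectors. By \eqref{BL}, Lemma~\ref{infinite} then holds for
subspaces of $K^r$.

Give $K$ the trivial absolute value, so that $\N$ is the cone of real filtrations
of $K^r$ of total weight zero. The weighted flag is a map $u_0\colon U\to\N$.
Locally it takes values in an apartment, with coordinates $a_k$. In particular
$\Phi(du_0)=\Phi_0$.

\step{Step 2: The energy identity.}
For a map $u\colon U\to\N$, put $\delta=\operatorname{dist}(u,u_0)$,
$w=du-M(u)$, and $f_S=b_S(u)-b_S(u_0)$. Define
\[
\Xi=\sum_Sf_S\,d^cm_S,\qquad
\Lambda=\sum_Sf_S\,dd^cm_S:=d\Xi-\sum_Sdf_S\wedge d^cm_S .
\]
Both are globally defined. Since $\sum_Sdb_S(u_0)\wedge d^cm_S=-\Phi_0$, equation
\eqref{wildid} becomes
\begin{equation}\label{wild}
\Phi(w)+2\Lambda=\Phi(du)-\Phi_0+2(d\Xi)^{1,1}.
\end{equation}
We claim that
\begin{equation}\label{wall}
\Lambda\ge-C\delta\,\omega .
\end{equation}
Indeed, $|f_S|\le C\delta$. The function $S\mapsto f_S$ vanishes on the empty and
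the full set, and it is submodular:
$f_{S\cup T}+f_{S\cap T}\le f_S+f_T$. For a constant family with these
properties, $\sum f_Sm_S$ is the Lov\'asz extension evaluated at $(-a_k)$, which
is a maximum of linear forms with coefficients $O(\max|f_S|)$ \cite{Lo}. As the
$dd^ca_k$ are bounded, \eqref{wall} follows in this case. The $dd^cm_S$ have
measure coefficients, so the inequality extends to continuous families. It
extends to $W^{1,2}$ families by mollification, which preserves submodularity.

\step{Step 3: A harmonic map.}
Exhaust $U$ by smoothly bounded domains $U_t$. Let $u_t$ minimize the energy on
$U_t$ among maps equal to $u_0$ outside $U_t$, and put $N_t=\int_U\delta_t$.
Integrating \eqref{wild} gives
$\int(\Phi(w_t)+2\Lambda_t)\wedge\omega^{n-1}\le0$. With \eqref{wall}, this yields
\begin{equation}\label{bound}
\int|w_t|^2+\operatorname{mass}(\Lambda_t)\le CN_t .
\end{equation}

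On a small ball of radius $s$, the map $u_0$ is within $Cs^2$ of a harmonic map
to an apartment. The distance between harmonic maps is subharmonic, so
$\Delta\delta_t\ge-C$ on $U_t$. Use $\psi$ as a barrier near $D$ and the mean
value inequality elsewhere. For a fixed compact set $\Omega$, this gives
$\delta_t\le C(1+\psi+\int_\Omega\delta_t)$. Hence
\begin{equation}\label{compact}
N_t\le C\Big(1+\int_\Omega\delta_t\Big).
\end{equation}

Suppose $N_t\to\infty$ along a subsequence. By \eqref{bound}, the rescaled maps
$u_t/N_t$ to the cone have energy tending to zero on compact sets. A further
subsequence converges in $W^{1,2}_{\rm loc}$ to a constant $y\in\N$, which is not
the vertex by \eqref{compact}. So $\Lambda_t/N_t$ converges to
$dd^c\sum_Sb_S(y)m_S$, and this current has finite mass by \eqref{bound}.

Let $L$ run over the proper non-zero steps of the filtration $y$, and let $c_L>0$
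be the gaps between its consecutive weights. Then
\[
b_S(y)=-\sum_Lc_L\Big(\dim(L\cap V_S)-\frac{|S|\dim L}{r}\Big),
\quad\text{so}\quad \sum_Sb_S(y)m_S=\sum_Lc_LB_L .
\]
Each $dd^cB_L$ is bounded below, so each has finite mass. This contradicts
Step 1.

Thus $N_t$ is bounded. By \eqref{bound} and the interior Lipschitz estimate of
\cite{GS}, a subsequence of the $u_t$ converges locally uniformly to a harmonic
map $u$. By lower semicontinuity, $w\in L^2$ and $\Lambda$ has finite mass.

\step{Step 4: Conclusion.}
Let $a_k^\dagger$ be the imaginary part of
$\tilde{\mathfrak a}_k-\frac1r\sum_j\tilde{\mathfrak a}_j$. By
Lemma~\ref{weights}(1) and the Cauchy--Riemann equations, the form
$\xi_k=d^ca_k-da_k^\dagger$ is bounded. Moreover
\[
dd^c\Phi_0=-\sum_k(dd^ca_k)^2=-d\sum_k\xi_k\wedge dd^ca_k,
\]
and the last sum is globally defined by Lemma~\ref{weights}(2). So \eqref{wild}
and Lemma~\ref{bochner} show that $u$ is pluriharmonic. Since $M$ has moderate
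growth, Lemma~\ref{spectral} shows that $u$ is constant.

But then $M=-w$ is square integrable, and so is each $da_k$. Hence no difference
$\mathfrak a_k-\mathfrak a_{k'}$ has a pole. Every endomorphism of $V$ is
therefore a flat section of $\operatorname{End}E$ of moderate growth, that is, an
endomorphism of $E$. Since $E$ is irreducible, $r=1$.
\end{proof}

\section{The algebraicity theorem}\label{general}

Let $g\colon X\to Z$ be a fibration with very general fibre $F$, and let $E$ be a
connection on $X$. Put $G=\Gal(E)$ and $H=\Gal(E|_F)\subset G$.

\subsection{Restriction to fibres}

\begin{lemma}\label{descent}
The largest trivial subconnection of $E|_F$ is the restriction of a subconnection
$g^*E_Z\subset E$. In particular, $V^H$ is $G$-stable for every representation
$V$ of $G$. If $H$ is trivial, then $E\cong g^*E_Z$ with $\Gal(E_Z)=G$.
\end{lemma}

\begin{proof}
Let $\mathscr K_k\subset g_*E_0(kD)$ be the coherent subsheaf of sections that
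are flat along the fibres. By generic base change, its fibre at a very general
point consists of all flat sections of $E_0(kD)|_F$, for every $k$. Choose $k$
for which the rank is maximal.

If $s$ is a local section of $\mathscr K_k$, then $\nabla s$ lies generically in
$g^*\Omega_Z^1\otimes E$. Its components are flat along the fibres, because
$\nabla^2=0$. So $\nabla$ induces a meromorphic connection $E_Z$ on
$\mathscr K_k$, and evaluation embeds $g^*E_Z$ in $E$.

Applying this to the countably many tensor constructions on $E$ and their
subobjects gives the remaining assertions.
\end{proof}

\begin{lemma}\label{solvable}
If $G$ is connected semisimple and $H$ is virtually solvable, then $H$ is finite.
\end{lemma}

\begin{proof}
Let $V$ be an irreducible representation of $G$, with associated connection
$E_V$. Fix a simple $H$-submodule of $V$. Let $S\subset V$ be the largest
$H$-submodule all of whose composition factors are isomorphic to it. Then
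$\Hom_H(S,V/S)=0$, so $S$ is isolated among the $H$-submodules of $V$. We claim
that $S=V$.

Subconnections of $E_V$ on fibres of $g$ define cycles in the projectivization of
a lattice. By (F1), they form countably many constructible families with compact
closures. As $F$ is very general, $S$ belongs to a family $T$ that dominates $Z$.
Since $S$ is isolated, $T\to Z$ is generically finite, and $S$ corresponds to a
very general point of $T$.

On the resulting cover of $X$ we get a subsheaf $S_T$ of $E_V$ which is flat
along the fibres. Its second fundamental form therefore takes values in the
pullback of $\Omega^1_T$, and its components are homomorphisms $S_T\to E_V/S_T$
that are flat along the fibres. They vanish on our very general fibre, hence
identically. So $S_T$ is a subconnection. As $G$ is connected, it is still the
Galois group on the cover, and the claim follows.

Thus the number of characters of the solvable group $H^\circ$ occurring in $V$ is
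at most $[H:H^\circ]$. A non-trivial torus in $G$ has arbitrarily many weights in
suitable irreducible representations. Hence $H^\circ$ is unipotent.

It follows that $G/H$ is quasi-affine, so $H$ is the stabilizer of a vector $v$
in some representation of $G$. By Lemma~\ref{descent}, $H$ fixes the whole orbit
$Gv$. So $H$ is normal in $G$, and $H^\circ$ is trivial.
\end{proof}

\subsection{Moishezon fibrations}

\begin{lemma}\label{homog}
Suppose that $g$ is Moishezon, and that every meromorphic function on $X$ is
constant on the general fibre. Then $H$ is virtually abelian.
\end{lemma}

\begin{proof}
Replace $X$ by a bimeromorphic subvariety of $\PP(\mathscr E)$. Choose $m$ such
that $\mathscr H=g_*E_0(m)$ generically generates $E_0(m)$. For general $z$, let
$\widehat X_z\subset\mathscr E_z^*$ be the affine cone over the fibre. Over a
dense open subset of $\widehat X_z$, the pullback of $E^*$ is a subbundle of the
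trivial bundle with fibre $\mathscr H_z^*$. Its total space is thus a locally
closed subvariety of $A_z=\mathscr E_z^*\oplus\mathscr H_z^*$. Let
$C_z\subset A_z\oplus A_z$ be the closure of the set of its horizontal tangent
vectors. This algebraic variety determines the cone, the bundle and the
connection.

Let $Q$ be the bundle of pairs of frames of $\mathscr E$ and $\mathscr H$ over a
Zariski open subset of $Z$. It is principal under a product $\Gamma$ of two
general linear groups, and has a compactification that is projective over $Z$.
Expressing $C_z$ and a point of $X_z$ in a frame gives a $\Gamma$-equivariant
meromorphic map from $Q\times_ZX$ to the product of a Chow variety and a
projective space. Let $I$ be the closure of its image, an irreducible projective
variety.

Invariant rational functions on $I$ give meromorphic functions on $X$, and so are
constant along $X_z$. By Rosenlicht's theorem, they separate general orbits.
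Hence the stabilizer of $C_z$ has a dense orbit in $X_z$, and so does its
identity component $R$.

Pull $E^*$ back to $R$ along the orbit map of a general point of $\widehat X_z$.
The result is a left-invariant flat connection, so it is given by a Lie algebra
homomorphism $\operatorname{Lie}R\to\mathfrak{gl}_r$. Let $\mathfrak s$ be the
graph of this homomorphism, and let $\bar{\mathfrak s}$ be its algebraic hull in
$\operatorname{Lie}(R\times\GL_r)$. The graph of a fundamental solution is the
analytic subgroup with Lie algebra $\mathfrak s$. So the Lie algebra
$\mathfrak n$ of the Galois group on $R$ lies in
$\bar{\mathfrak s}\cap\mathfrak{gl}_r$.

By Chevalley's theorem,
$[\bar{\mathfrak s},\bar{\mathfrak s}]=[\mathfrak s,\mathfrak s]$. Hence
$[\mathfrak n,\mathfrak n]\subset\mathfrak s\cap\mathfrak{gl}_r=0$. Restricting to
a subvariety of $R$ that is generically finite over $X_z$, we see that $H^\circ$
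is abelian.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{main}]
We use induction on $\dim X$. Note that the theorem in a given dimension implies
Corollary~\ref{algdim}(2) in that dimension: apply it to a faithful
representation of the quotient of $\Gal(E)$ by its radical.

If $a(X)=\dim X$, then $X$ is projective and there is nothing to prove.
Otherwise, consider all fibrations $g\colon X'\to Z$ of covers of $X$ whose
general fibres have positive dimension and are contracted by all meromorphic
functions on $X'$. The algebraic reduction is one of them. Choose one with
$\dim F$ minimal, and replace $X$ by $X'$. After a further cover and Stein
factorization, $G$ is connected. By minimality, every meromorphic map over $Z$
from $X$ to a compact space is either constant or generically finite on $F$. By
(F2), either $F$ is projective or $a(F)=0$. We show that $H$ is virtually
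solvable in each case.

Suppose that $F$ is projective. If $g$ is Moishezon, Lemma~\ref{homog} applies.
If not, then no line bundle on a modification of $X$ has two independent sections
on $F$, since the associated map over $Z$ would be generically finite. In
particular $\kappa(F)\le0$. Also $q(F)>0$ by (F3), so the relative Albanese map
$X\dashrightarrow A$ is generically finite on $F$.

The map $F\to\operatorname{Alb}F$ is surjective, because a proper generating
subvariety of a torus has positive Kodaira dimension \cite[\S10]{Ue}. No divisor
of $A$ dominates $Z$, because twice a non-zero effective divisor on a torus
moves. So Lemma~\ref{torus} applies to $F$, and $H$ is abelian.

Suppose that $a(F)=0$. If $\dim F<\dim X$, then $H$ is virtually solvable by
induction. Otherwise $F=X$. If $X$ satisfies $(*)$, we apply Theorem~\ref{key}.
If some cover $X'$ has $q(X')>0$, its Albanese map is generically finite by
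minimality. Since $a(X')=0$, this map is surjective and the Albanese torus has no
divisors \cite[\S13]{Ue}. So Lemma~\ref{torus} applies to $X'$.

By Lemma~\ref{solvable}, $H$ is finite. It is then the monodromy group of $E|_F$.
By Selberg's lemma, we can pass to a cover on which the monodromy group of $E$ is
torsion-free. After Stein factorization $H$ becomes trivial. By
Lemma~\ref{descent}, $E\cong g^*E_Z$ with $\Gal(E_Z)$ semisimple. Since
$\dim Z<\dim X$, the theorem holds for $E_Z$. Pulling back the resulting cover of
$Z$ proves it for $E$.
\end{proof}

\section{$\mathscr D$-modules and Hodge modules}

\begin{proof}[Proof of Corollary~\ref{structure}]
The group $\Gal(E)$ is reductive. On a cover where it is connected, $E$ is a sum
of irreducible connections $E_j$, which remain irreducible on all further covers.
Let $r$ be the rank of $E_j$.

After a further cover, $\det E_j$ has an $r$-th root $L_j$. Indeed, its monodromy
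character has an $r$-th root on a subgroup of finite index, which defines a
regular connection. What remains is a connection of rank one with trivial
monodromy. This is given by its irregular value, a section of
$\mathcal O(*D)/\mathcal O$, and we divide that by $r$.

The Galois group of $E_j\otimes L_j^{-1}$ lies in $\mathrm{SL}_r$, and its
identity component acts irreducibly. That component is therefore semisimple.
Theorem~\ref{main} gives $E_j\cong L_j\otimes g^*W_j$ on a cover. We may take for
$g$ the algebraic reduction of a common cover.

If $E$ is regular, so are $L_j$ and $g^*W_j$, and hence $W_j$. If $E$ underlies a
polarizable complex VHS, so does each $E_j$ \cite{De}. Then $\det E_j$ and $L_j$
are unitary, and $g^*W_j$ underlies a polarizable VHS. Its monodromy is trivial
on the general fibre of $g$. By the theorem of the fixed part it is constant
along that fibre, so it descends to a dense Zariski open subset of $Y$.
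\end{proof}

A simple holonomic $\mathscr D$-module is the minimal extension of an irreducible
connection $E$ on a K\"ahler resolution of its support. Since $E$ is a summand of
$\pi_*\pi^*E$, it is a summand of one of the $\pi_*(L_j\otimes g^*W_j)$. This is
the description given in the introduction. For perverse sheaves one adds the
Riemann--Hilbert correspondence, and for Hodge modules the structure theorem
recalled in \cite[Theorem 2.15]{Vi}.

\begin{proof}[Proof of Corollary~\ref{algdim}]
Part (2) was noted in the proof of Theorem~\ref{main}. For (1), the local system
of the VHS is semisimple. Apply Corollary~\ref{structure} to its irreducible
summands, on a common cover. On the general fibre of $g$, the local system
becomes a sum of unitary local systems of rank one. By \cite{De}, a polarizable
VHS on such a local system has constant period map. So the rank of the period map
is at most $\dim Y\le a(X')=a(X)$.
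\end{proof}

\end{document}
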